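\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Vars}{Vars}

\title{Tight Worst-Case Degree Bounds for Polynomial Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

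\begin{document}
\maketitle

\begin{abstract}
We prove that, over any field, every unsatisfiable system of
degree-$k$ equations in $n$ Boolean variables has a polynomial calculus
refutation of degree $n/2+k+O(\sqrt{n\log n})$. This halves the
standard upper bound, and the constant $1/2$ is optimal over every
field, already for CNF formulas of large constant width. In particular,
the resolution width lower bounds $(1-\eps)n$ of [Beck and
Impagliazzo~'13] have no analogue for polynomial calculus degree. The
result extends to all finite domains. It implies that a low-degree
system over a fixed field $\F_q$ with $2^{o(n)}$ solutions has
Gr\"obner basis solving degree at most $(q-1)n/2+o(n)$, with no
genericity assumption. The proof turns a hypothetical degree lower
bound into matrices that commute and satisfy the equations up to errors
of small rank. We then show that errors of relative rank $1/(8n^3)$ are
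already small enough to force a true solution.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\F$ be a field, and suppose that the polynomials
$f_1,\ldots,f_m\in\F[x_1,\ldots,x_n]$ have no common zero in
$\{0,1\}^n$. Then the constant $1$ lies in the ideal generated by
\begin{equation}
\label{eq:axioms}
f_1,\ \ldots,\ f_m,\quad x_1^2-x_1,\ \ldots,\ x_n^2-x_n .
\end{equation}
A \emph{polynomial calculus refutation} certifies this by deriving $1$
from~\eqref{eq:axioms}, where each step either takes a linear
combination of earlier polynomials or multiplies one of them by a
variable. The \emph{degree} of the refutation is the largest degree of
a polynomial in it. Clegg, Edmonds, and Impagliazzo~\cite{CEI96}
introduced this proof system to model Gr\"obner basis computations, and
showed that a refutation of degree~$d$, if one exists, can be found
with $n^{O(d)}$ field operations.

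Degree has been the central measure for the system ever since. Lower
bounds on it are known for the pigeonhole principle~\cite{Raz98},
subset sum~\cite{IPS99}, Tseitin formulas~\cite{BGIP01}, and random CNF
formulas~\cite{BI10,AR03}. Strong enough degree bounds imply size
bounds, both for polynomial calculus itself~\cite{IPS99} and, by recent
work of Pang~\cite{Pan26}, for resolution over polynomials.

In this paper we ask how large the degree can be in the worst case.
Going through all assignments refutes any unsatisfiable CNF formula in
degree~$n$, and any unsatisfiable multilinear system in degree~$n+1$.
These are still the general upper bounds in use (see, for instance,
\cite[Section~6]{Pan26}). They cannot be improved for axioms of
degree~$n$, so the case of interest is that of low-degree axioms, such
as the clauses of a $k$-CNF formula.

For width in resolution, which is the counterpart of degree, the answer
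is known. Beck and Impagliazzo~\cite{BI13} constructed $k$-CNF formulas
that require width $(1-\eps_k)n$, where $\eps_k\to0$ as $k\to\infty$,
and Bonacina and Talebanfard~\cite{BT16} improved the rate of
convergence. Thus exhaustive search is essentially optimal there. For
polynomial calculus the known lower bounds stop at about $n/2$, a value
attained over the reals by a single linear equation~\cite{IPS99}. To
our knowledge it has been open whether $k$-CNF formulas can require
degree $(1-\eps_k)n$, and no upper bound $cn$ with a constant $c<1$
independent of~$k$ has been known.

Better upper bounds are available when all monomials of some degree can
be rewritten in lower degree. The closest earlier work we know of is
by Conneryd~\cite{Con26}, who uses this criterion to prove degree upper
bounds for \emph{random} CNF formulas. In computer algebra, the
\emph{solving degree} of Gr\"obner basis algorithms~\cite{CG23} has
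similarly been bounded in terms of the degree of
regularity~\cite{ST21,Sal23,DS26}. That parameter depends only on the
top-degree parts of the equations, however, and for a system
over~$\F_q$ with the field equations it can be close to $(q-1)n$.

\subsection{Our Contribution}

We show that the lower bounds stop at $n/2$ because this is the right
answer.

\begin{theorem}[informal]
\label{th:informal}
Over any field, every unsatisfiable system of polynomial equations of
degree at most~$k$ in $n$ Boolean variables has a polynomial calculus
refutation of degree $n/2+k+O(\sqrt{n\log n})$.
\end{theorem}

The hidden constant is absolute, and nothing is assumed about the number
of equations, their structure, or their coefficients.\footnote{The
theorem should not be confused with the exactness of the sums-of-squares
hierarchy at level roughly~$n/2$~\cite{FSP16}. There $n/2$ is the degree
of the polynomials that get squared, so the certificates have degree
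about~$n$.}
Over the reals the bound matches~\cite{IPS99} up to the lower-order
term. For CNF formulas we obtain the following picture.

\begin{theorem}
\label{th:cnf}
Fix a field. Let $d_k(n)$ be the largest degree needed to refute an
unsatisfiable $k$-CNF formula over $n$ variables, and let
$\gamma_k=\limsup_{n\to\infty}d_k(n)/n$. Then for all $k\ge100$,
\[
\frac12-\frac{4}{\sqrt k}\ \le\ \gamma_k\ <\ \frac12 .
\]
\end{theorem}

Our contribution here is the upper bound. The lower bound is the method
of Alekhnovich and Razborov~\cite{AR03} applied to random formulas with
attention to constants, and a union bound with the same loss of order
$n/\sqrt k$ appears in~\cite{Con26}. We do not claim that half as new,
and prove it only to keep the paper self-contained.

Theorem~\ref{th:informal} extends to variables with $q$ possible values,
with $(q-1)n/2$ in place of $n/2$. It follows that, for fixed $q$
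and~$k$, every degree-$k$ system over~$\F_q$ with $2^{o(n)}$ solutions
has solving degree at most $(q-1)n/2+o(n)$ once the field equations are
added (Corollary~\ref{cor:solving}). All of these are statements about
degree. They do not give faster algorithms, since at least half of all
multilinear monomials have degree at most~$n/2$.

\subsection{Techniques}

We assume that a system has no refutation of degree~$D$, with $D$
somewhat above $n/2$, and deduce that it has a solution. There are
three steps.

\paragraph{(i) Represent the variables by matrices}
Let $V$ be the space of polynomials of degree at most~$D$ modulo those
derivable in degree~$D$. Multiplication by a variable acts on~$V$,
except in the top degree, where we define it arbitrarily. If the top
degrees contribute nothing to~$V$, we get commuting matrices that
satisfy the equations, and a common eigenvector gives a solution. This
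is the classical link between normal forms and commuting
matrices~\cite{Mou99}; see~\cite{GRT26} for a recent use of commuting
projections to decode Boolean solutions. In our situation the top
degrees do contribute, and so all identities hold only up to errors.

\paragraph{(ii) Show that the errors have small rank}
The space $V$ has a basis of monomials that is closed under taking
divisors. By Harris's inequality, high-degree monomials are no more
frequent in such a set than among all multilinear monomials. (Nie and
Wang~\cite{NW15} apply correlation inequalities to standard monomials
in the same way.) Hence for $D=n/2+k+O(\sqrt{n\log n})$ the errors
have rank at most $\dim V/(8n^3)$, however small $V$ may be.

\paragraph{(iii) Pass from small rank errors to a true solution}
This is the main step. Matrices that almost commute in rank have been
studied in~\cite{EG21,BBG24} for a fixed number of matrices, whereas we
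need good bounds as this number grows. Splitting into cases on one
variable after another may double the error each time, and a total loss
of $2^n$ is far more than step~(ii) can pay for.

We instead tensor $V$ with a large ``memory'' that has one register for
each assignment. A product of only $2n+1$ factors gives an operator~$E$
that acts on the register whose address is~$x$. We compare $E$ with an
operator~$T$ that acts on all registers alike. By symmetry, $TE-ET$ has
almost full rank. If the system is unsatisfiable, on the other hand,
then $T$ splits into $n+1$ parts, each of which almost commutes
with~$E$. The exponentially many cases are thus handled side by side in
different registers, and the total loss is only $O(n^3)$. The idea of
saving an exponential factor by permuting a memory that ranges over all
truth tables comes from Potechin's amortized branching
programs~\cite{Pot17}, which are related to Razborov's bound on
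submodular complexity measures~\cite{Raz92}.

\subsection{Organization of This Paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:approx}
carries out step~(iii), which does not involve polynomial calculus.
Section~\ref{sec:upper} contains steps (i) and~(ii), followed by the
formal main theorem and its consequences. The matching lower bound is in
Section~\ref{sec:lower}, and Section~\ref{sec:conclusion} lists some
questions that remain.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $\F$ is a field, $\Sigma\subseteq\F$ is a finite set of size
$q\ge2$, and $n,k$ are positive integers. The Boolean case is
$\Sigma=\{0,1\}$. We write $[n]=\{1,\ldots,n\}$ and
$P=\F[x_1,\ldots,x_n]$, and let $P_D$ be the space of polynomials of
degree at most~$D$.

A \emph{system} is a set $\cF\subseteq P$. A \emph{solution} is a
common zero of~$\cF$ in~$\Sigma^n$, and $\cF$ is \emph{unsatisfiable} if
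there is none. The \emph{domain axioms} are the polynomials
$B(x_1),\ldots,B(x_n)$, where $B(z)=\prod_{b\in\Sigma}(z-b)$. For
$b\in\Sigma$, we let $\delta_b(z)$ be the polynomial of degree $q-1$ that
is $1$ at~$b$ and $0$ on the rest of~$\Sigma$. The next fact follows by
dividing by the domain axioms.

\begin{fact}[{\cite[Theorem~1.1]{Alo99}}]
\label{fact:grid}
If $p\in P$ vanishes on $\Sigma^n$, then $p=\sum_i h_iB(x_i)$ for
polynomials $h_i$ with $\deg h_i\le\deg p-q$.
\end{fact}

\begin{definition}[Polynomial calculus]
A \emph{derivation} of $g$ from $\cF$ is a sequence of polynomials ending
in~$g$, each of which is a member of~$\cF$, a domain axiom, a linear
combination of two earlier polynomials, or a variable times an earlier
polynomial. Its \emph{degree} is the largest degree in the sequence. A
\emph{refutation} is a derivation of~$1$. We write $I_D=I_D(\cF)$ for the
set of polynomials that have derivations of degree at most~$D$.
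\end{definition}

The set $I_D$ is a linear subspace of $P_D$. Multiplying by one variable
at a time and adding up shows that
\begin{equation}
\label{eq:closure}
f\in I_D\ \text{ and }\ \deg p+\deg f\le D
\quad\Longrightarrow\quad pf\in I_D .
\end{equation}

A \emph{$k$-CNF formula} is a conjunction of clauses, each with at most
$k$ literals over distinct variables. We view it as a Boolean system by
identifying the clause
$\bigvee_{i\in S}x_i\vee\bigvee_{i\in S'}\overline{x}_i$ with the
polynomial $\prod_{i\in S}(1-x_i)\prod_{i\in S'}x_i$.

Fix a monomial order that is \emph{graded}, meaning that monomials of
smaller degree come first. If $I$ is a linear subspace of $P_D$ (or
of~$P$), then a monomial in $P_D$ (or in~$P$) is \emph{standard} for~$I$
if it is not the leading monomial of a nonzero member of~$I$. By
Gaussian elimination, every polynomial $g$ in the ambient space is
congruent modulo~$I$ to a unique linear combination of standard
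monomials. This \emph{normal form} has degree at most $\deg g$.

\section{A Nullstellensatz for Approximate Solutions}
\label{sec:approx}

A solution of $\cF$ is the same thing as an algebra homomorphism
$P\to\F$ that sends $\cF$ and the domain axioms to zero. We now allow
the values to be matrices, and ask for the identities to hold only in
low degree and only on a large subspace.

\begin{definition}[Approximate solution]
\label{def:approx}
An \emph{$(r,\eps)$-approximate solution} of $\cF$ consists of a nonzero
finite-dimensional vector space~$V$ over~$\F$, a subspace $V_0$ with
$\dim V_0\ge(1-\eps)\dim V$, and a linear map $\rho\colon P\to\End(V)$
with $\rho(1)=\Id$, such that for every $v\in V_0$:
\begin{enumerate}
\item[(A1)] $\rho(p)\rho(p')v=\rho(pp')v$ whenever $\deg p+\deg p'\le r$;
\item[(A2)] $\rho(f)v=0$ whenever $f$ is in $\cF$ or is a domain axiom.
\end{enumerate}
\end{definition}

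The subspace $V_0$ need not be invariant under the operators $\rho(p)$.
The goal of this section is the following theorem.

\begin{theorem}
\label{th:approx}
Let $r=k+4(q-1)$ and $\eps=1/(8n^3)$. If a system $\cF\subseteq P_k$ has
an $(r,\eps)$-approximate solution, then it has a solution.
\end{theorem}

For the rest of the section we fix these values of $r$ and~$\eps$ and an
approximate solution $(V,V_0,\rho)$.

\subsection{Rewriting with Small Rank Errors}

Let $H$ be a nonzero finite-dimensional vector space, to be chosen
below, and put $N=\dim(V\otimes H)$. A \emph{matrix polynomial} is a
finite sum $M=\sum_u u\,M_u$ over monomials~$u$, with coefficients
$M_u\in\End(H)$. Its degree is the largest degree of a monomial $u$ with
$M_u\ne0$. We can evaluate $M$ at a point $\alpha\in\Sigma^n$ to get
$M(\alpha)\in\End(H)$. We can also evaluate it at the approximate
solution to get
\[
\wh M=\sum_u\rho(u)\otimes M_u\ \in\ \End(V\otimes H).
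\]
The map $M\mapsto\wh M$ is linear, and $\wh M=\Id\otimes M$ when $M$ is
constant.

For operators $A,A'$ on $V\otimes H$ we write $A\approx_c A'$ if
$\rank(A-A')\le c\,\eps N$. This relation is preserved when both sides
are multiplied on the left or on the right by any operator. The
subscripts add up when two such relations are chained or summed.

\begin{lemma}[Rewriting]
\label{lem:rewrite}
Suppose that two products of matrix polynomials $M_1\cdots M_s$ and
$L_1\cdots L_{s'}$ agree at every point of $\Sigma^n$, and that in each
product the degrees of the factors sum to at most~$r$. Then
$\wh M_1\cdots\wh M_s\approx_1\wh L_1\cdots\wh L_{s'}$.
\end{lemma}

\begin{proof}
The subspace $V_0\otimes H$ has codimension at most $\eps N$, so it
suffices to show that the two operators agree on it. If
$\deg M+\deg L\le r$, $v\in V_0$, and $h\in H$, then (A1) gives
\[
\wh M\wh L\,(v\otimes h)
=\sum_{u,u'}\rho(u)\rho(u')v\otimes M_uL_{u'}h
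=\wh{ML}\,(v\otimes h).
\]
Applying this repeatedly, starting with the two rightmost factors, we
see that $\wh M_1\cdots\wh M_s$ agrees on $V_0\otimes H$ with $\wh M$ for
$M=M_1\cdots M_s$. The same holds for $L=L_1\cdots L_{s'}$.

In a basis of~$H$, each entry $p$ of $M-L$ has degree at most~$r$ and
vanishes on~$\Sigma^n$. By Fact~\ref{fact:grid}, (A1), and (A2), we have
$\rho(p)v=\sum_i\rho(h_i)\rho(B(x_i))v=0$ for $v\in V_0$. Hence
$\wh M-\wh L$ vanishes on $V_0\otimes H$.
\end{proof}

The relative error in this lemma does not depend on~$H$. We are
therefore free to make $H$ very large, as long as we rewrite only a few
times.

\subsection{A Memory Addressed by the Variables}

We take
\[
H=\bigotimes_{a\in\Sigma^n}\F^2
\]
and call the factor indexed by $a$ the \emph{register} with
\emph{address}~$a$. An operator on $H$ is \emph{supported on}
$S\subseteq\Sigma^n$ if it is the tensor product of an operator on the
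registers in~$S$ with the identity on the other registers. The operators
supported on~$S$ form an algebra, and operators supported on disjoint
sets commute.

Let $Y_a$ and $Z_a$ be the operators that apply the matrices
\[
Y=\begin{pmatrix}0&1\\0&0\end{pmatrix}
\qquad\text{and}\qquad
Z=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
respectively, to register~$a$. All we need about these matrices is that
$YZ-ZY=\mathrm{diag}(1,-1)$ is invertible over every field.

For a permutation $\pi$ of the addresses, let $\Lambda(\pi)\in\End(H)$
be the operator that moves the content of each register $a$ to register
$\pi(a)$. Then $\Lambda(\pi\pi')=\Lambda(\pi)\Lambda(\pi')$, and
conjugation by $\Lambda(\pi)$ sends $Y_a$ to $Y_{\pi(a)}$ and $Z_a$ to
$Z_{\pi(a)}$. If $\pi$ fixes all addresses outside~$S$, then
$\Lambda(\pi)$ is supported on~$S$.

Fix an element $o\in\Sigma$ and let $\mathbf o=(o,\ldots,o)$. For
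$j\in[n]$ and $b\in\Sigma$, let $\tau_{j,b}$ be the permutation of the
addresses that exchanges the values $o$ and~$b$ in coordinate~$j$ (the
identity if $b=o$). Define the matrix polynomials
\[
U_j=\sum_{b\in\Sigma}\delta_b(x_j)\,\Lambda(\tau_{j,b}),
\]
which have degree at most $q-1$. At a point $\alpha\in\Sigma^n$ their
values $U_j(\alpha)=\Lambda(\tau_{j,\alpha_j})$ commute with each other
and square to the identity. The two operators that we will compare are
\begin{equation}
\label{eq:ET}
E=\wh U_1\cdots\wh U_n\,\wh Z_{\mathbf o}\,\wh U_n\cdots\wh U_1
\qquad\text{and}\qquad
\wh T,\quad\text{where } T=\sum_{a\in\Sigma^n}Y_a .
\end{equation}
If the product defining $E$ were evaluated at a true point~$\alpha$, it
would equal~$Z_\alpha$. In this sense $E$ applies $Z$ to the register
with address~$x$.

\begin{lemma}
\label{lem:large}
$\rank(\wh TE-E\wh T)\ge(1-2n\eps)N$.
\end{lemma}

\begin{proof}
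The operator $T$ commutes with every $\Lambda(\pi)$. So
$\wh T=\Id\otimes T$ commutes exactly with each
$\wh U_j=\sum_b\rho(\delta_b(x_j))\otimes\Lambda(\tau_{j,b})$. Since
$Y_a$ commutes with $Z_{\mathbf o}$ for $a\ne\mathbf o$, we get
\[
\wh TE-E\wh T
=\wh U_1\cdots\wh U_n\,
\bigl(\Id\otimes(Y_{\mathbf o}Z_{\mathbf o}-Z_{\mathbf o}Y_{\mathbf o})\bigr)\,
\wh U_n\cdots\wh U_1 .
\]
The middle factor is invertible. By Lemma~\ref{lem:rewrite} we have
$\wh U_j\wh U_j\approx_1\Id$, so each of the other $2n$ factors has a
kernel of dimension at most $\eps N$.
\end{proof}

Next we show that $E$ almost leaves alone the registers whose addresses
differ from $x$ in a given coordinate. Call a matrix polynomial $M$
\emph{$i$-inner} if, for every $\alpha\in\Sigma^n$, the operator
$M(\alpha)$ is supported on $\{a: a_i=\alpha_i\}$. Call it
\emph{$i$-outer} if $M(\alpha)$ is always supported on
$\{a: a_i\ne\alpha_i\}$. An $i$-inner and an $i$-outer matrix polynomial
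commute at every point of~$\Sigma^n$.

\begin{lemma}
\label{lem:local}
For every $i\in[n]$ there are $i$-inner matrix polynomials
$G_1,\ldots,G_{2n-1}$, each of degree at most $2(q-1)$, such that
$E\approx_{n^2+3n-3}\wh G_1\cdots\wh G_{2n-1}$.
\end{lemma}

\begin{proof}
We transform the product in~\eqref{eq:ET} by Lemma~\ref{lem:rewrite} and
count the steps. In each step the factors being replaced, and those
replacing them, have total degree at most $4(q-1)\le r$.

First move both copies of $\wh U_i$ next to $\wh Z_{\mathbf o}$. This
takes at most $2(n-1)$ exchanges of neighbouring factors. On $\Sigma^n$,
the product $U_iZ_{\mathbf o}U_i$ agrees with the $i$-inner matrix
polynomial $\sum_b\delta_b(x_i)Z_{\tau_{i,b}(\mathbf o)}$. So one more
step replaces the three middle factors by a single $i$-inner factor.

It remains to deal with the $n-1$ nested pairs of factors $\wh U_j$ with
$j\ne i$. The permutation $\tau_{j,b}$ does not change coordinate~$i$.
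For $c\in\Sigma$ we can therefore define a permutation
$\tau_{j,b}^{=c}$ that acts like $\tau_{j,b}$ on the addresses with
$a_i=c$ and fixes the others. Similarly, let $\tau_{j,b}^{\ne c}$ act
like $\tau_{j,b}$ on the addresses with $a_i\ne c$ and fix the others.
Put
\[
U_j^{\inn}=\sum_{b,c\in\Sigma}\delta_b(x_j)\delta_c(x_i)\,\Lambda(\tau_{j,b}^{=c}),
\qquad
U_j^{\out}=\sum_{b,c\in\Sigma}\delta_b(x_j)\delta_c(x_i)\,\Lambda(\tau_{j,b}^{\ne c}).
\]
These are $i$-inner and $i$-outer, respectively, and have degree at most
$2(q-1)$. On $\Sigma^n$ they satisfy
$U_j=U_j^{\inn}U_j^{\out}=U_j^{\out}U_j^{\inn}$ and
$U_j^{\out}U_j^{\out}=\Id$.

We treat the pairs from the inside out. When we reach the $s$th pair,
the operator $C$ between its two members is a product of $2s-1$ factors
$\wh G$ with $G$ being $i$-inner. Moving $\wh U_j^{\out}$ past these
factors one at a time, we obtain
\[
\wh U_j\,C\,\wh U_j
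\ \approx_2\
\wh U_j^{\inn}\wh U_j^{\out}\,C\,\wh U_j^{\out}\wh U_j^{\inn}
\ \approx_{2s-1}\
\wh U_j^{\inn}\,C\,\wh U_j^{\out}\wh U_j^{\out}\wh U_j^{\inn}
\ \approx_1\
\wh U_j^{\inn}\,C\,\wh U_j^{\inn}.
\]
The result is a product of $2s+1$ factors of the required kind. The
total number of steps is at most
$(2n-1)+\sum_{s=1}^{n-1}(2s+2)=n^2+3n-3$.
\end{proof}

So far we have not used the system $\cF$. It enters through a
decomposition of~$T$.

\begin{proof}[Proof of Theorem~\ref{th:approx}]
Suppose that $\cF$ has no solution. For each address $a\in\Sigma^n$,
choose a scalar multiple $f_a$ of a member of~$\cF$ such that
$f_a(a)=1$. Expanding $f_a$ around the point~$a$, we can write
\[
1=f_a+\sum_{i=1}^n(x_i-a_i)\,g_{a,i}
\]
with $\deg g_{a,i}\le k-1$. Multiplying by $Y_a$ and summing over $a$
gives an identity $T=T_0+T_1+\cdots+T_n$ of matrix polynomials, where
\[
T_0=\sum_a f_a\,Y_a
\qquad\text{and}\qquad
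T_i=\sum_a(x_i-a_i)\,g_{a,i}\,Y_a\quad\text{for } i\in[n].
\]

By (A2), the operator $\wh T_0$ vanishes on $V_0\otimes H$. Hence
$\wh T_0\approx_1 0$, and so $\wh T_0E\approx_2E\wh T_0$.

Now let $i\in[n]$. The matrix polynomial $T_i$ has degree at most~$k$.
It is $i$-outer, because the coefficient of $Y_a$ in $T_i(\alpha)$ is
zero when $a_i=\alpha_i$. Take $G_1,\ldots,G_{2n-1}$ from
Lemma~\ref{lem:local}. Since $k+2(q-1)\le r$, Lemma~\ref{lem:rewrite}
moves $\wh T_i$ past each $\wh G_\ell$ in one step. Therefore
\[
\wh T_iE
\ \approx_{n^2+3n-3}\ \wh T_i\,\wh G_1\cdots\wh G_{2n-1}
\ \approx_{2n-1}\ \wh G_1\cdots\wh G_{2n-1}\,\wh T_i
\ \approx_{n^2+3n-3}\ E\wh T_i .
\]

Adding up over $i=0,1,\ldots,n$, we find that $\wh TE-E\wh T$ has rank
at most $\bigl(2+n(2n^2+8n-7)\bigr)\eps N$. Together with
Lemma~\ref{lem:large}, this gives
\[
1\le(2n^3+8n^2-5n+2)\,\eps\le7n^3\eps=\tfrac78 ,
\]
which is a contradiction.
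\end{proof}

\section{Degree Upper Bounds from Approximate Solutions}
\label{sec:upper}

To apply Theorem~\ref{th:approx}, we have to build an approximate
solution for any system that has no refutation of degree a little above
$(q-1)n/2$.

\subsection{Standard Monomials and Approximate Solutions}

We identify monomials with their exponent vectors~$e$ and write
$|e|=\sum_ie_i$. A \emph{down-set} is a subset of $\{0,\ldots,q-1\}^n$
that is closed under decreasing coordinates, that is, under taking
divisors.

\begin{lemma}
\label{lem:construct}
Let $\cF\subseteq P_k$, let $t\ge0$ and $r\ge\max\{k,q\}$ be integers,
and put $D=t+r$. Suppose that $1\notin I_D$. Then the set $\Delta$ of
standard monomials for $I_D$ in $P_D$ is a nonempty down-set. If at most
an $\eps$~fraction of its members have degree greater than~$t$, then
$\cF$ has an $(r,\eps)$-approximate solution.
\end{lemma}

\begin{proof}
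We have $1\in\Delta$ because $1\notin I_D$. If $u$ is the leading
monomial of $f\in I_D$, then $\deg f=\deg u$, since the order is graded.
So by~\eqref{eq:closure}, every multiple of $u$ of degree at most~$D$ is
also the leading monomial of a member of~$I_D$. Thus $\Delta$ is closed
under taking divisors. It does not contain $x_i^q$, as $B(x_i)\in I_D$.
Hence $\Delta$ is a down-set.

Let $V=P_D/I_D$, and write $\overline g$ for the class of~$g$. The
classes $\overline m$ with $m\in\Delta$ form a basis of~$V$. Let $V_0$
be spanned by those with $\deg m\le t$, so that
$\dim V_0\ge(1-\eps)\dim V$. For any monomial $u$ and any $m\in\Delta$,
set
\[
\rho(u)\,\overline m=
\begin{cases}
\overline{um}&\text{if }\deg(um)\le D,\\
0&\text{otherwise,}
\end{cases}
\]
and extend linearly in both arguments. Then $\rho(1)=\Id$. We claim that
\begin{equation}
\label{eq:action}
\rho(p)\,\overline g=\overline{pg}
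\qquad\text{whenever }\deg p+\deg g\le D .
\end{equation}
Indeed, let $g'$ be the normal form of~$g$. As $\deg g'\le\deg g$, the
definition gives $\rho(p)\overline g=\overline{pg'}$. The difference
$g-g'$ lies in $I_D$ and has degree at most $\deg g$, so
$p(g-g')\in I_D$ by~\eqref{eq:closure}. This proves the claim.

Now let $m\in\Delta$ have degree at most~$t$. If
$\deg p+\deg p'\le r$, then~\eqref{eq:action} yields
\[
\rho(p)\rho(p')\overline m=\rho(p)\overline{p'm}
=\overline{pp'm}=\rho(pp')\overline m ,
\]
which is (A1). If $f$ is in $\cF$ or is a domain axiom, then
$\deg f\le r$. Hence $\rho(f)\overline m=\overline{fm}=0$
by~\eqref{eq:action} and~\eqref{eq:closure}, which is (A2).
\end{proof}

\begin{remark}
In the proof of~\eqref{eq:action} we multiplied the polynomial $g-g'$,
whose derivation may have had much higher degree than the polynomial
itself. This is not allowed in the static Nullstellensatz proof system,
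and there our main theorem is false. Over the reals, the equation
$\sum_ix_i=n+1$ requires Nullstellensatz degree at
least~$n$~\cite{FSTW21}.
\end{remark}

\begin{lemma}
\label{lem:tail}
Let $\Delta$ be a nonempty down-set and let $y>0$. The fraction of
$e\in\Delta$ with $|e|\ge(q-1)(n/2+y)$ is at most $\exp(-2y^2/n)$.
\end{lemma}

\begin{proof}
Choose $e$ uniformly from $\{0,\ldots,q-1\}^n$, and let $A$ be the event
$|e|\ge(q-1)(n/2+y)$. The event $A$ is increasing and the event
$e\in\Delta$ is decreasing. Under a product measure on a product of
chains, two such events are negatively correlated~\cite{Har60,FKG71}.
So $\Pr[A\mid e\in\Delta]\le\Pr[A]$. The numbers $e_i/(q-1)$ are
independent, lie in $[0,1]$, and have mean $1/2$. Hoeffding's inequality
therefore gives $\Pr[A]\le\exp(-2y^2/n)$.
\end{proof}

\subsection{Statement of Main Result and Consequences}

We can now state and prove Theorem~\ref{th:informal} in its precise
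form.

\begin{theorem}
\label{th:main}
Let $\F$ be any field and let $\Sigma\subseteq\F$ have size $q\ge2$.
Every system $\cF\subseteq P_k$ with no solution in $\Sigma^n$ has a
polynomial calculus refutation of degree at most
\[
D(n,q,k)=k+(q-1)\Bigl(\frac n2+\sqrt{\tfrac32\,n\ln(2n)}+4\Bigr).
\]
\end{theorem}

\begin{proof}
Let $y=\sqrt{\frac32n\ln(2n)}$, so that $\exp(-2y^2/n)=1/(8n^3)$. Put
$t=\lfloor(q-1)(n/2+y)\rfloor$ and $r=k+4(q-1)$, and note that
$t+r\le D(n,q,k)$. If $1\notin I_{t+r}$, then
Lemmas~\ref{lem:construct} and~\ref{lem:tail} give an
$(r,1/(8n^3))$-approximate solution of~$\cF$. By
Theorem~\ref{th:approx} the system then has a solution, contrary to
assumption.
\end{proof}

Our first consequence concerns satisfiable systems over finite fields.
When $\Sigma=\F=\F_q$, the domain axioms are the field equations
$x_i^q-x_i$. The space $I_D$ is then the row space reached by Gaussian
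elimination on the degree-$D$ Macaulay matrix, where multiples of rows
that fall in degree are added back. The \emph{solving degree} for a
graded order is the least~$D$ such that this space contains a Gr\"obner
basis~\cite[Section~1]{CG23}.

\begin{corollary}
\label{cor:solving}
Let $\Sigma=\F=\F_q$, and let $\cF\subseteq P_k$ have $\nu\ge1$
solutions. For any graded order, the solving degree of $\cF$ together
with the field equations is at most $D(n,q,k)+qd$, where
$d=(q-1)\log_q\nu+1$.
\end{corollary}

\begin{proof}
The ideal generated by $\cF$ and the field equations consists of all
polynomials that vanish on the solutions, so it has exactly $\nu$
standard monomials. They form a down-set. Hence each standard monomial
$e$ satisfies
\[
\nu\ge\prod_i(e_i+1)\ge q^{|e|/(q-1)},
\]
where we used that $z+1\ge q^{z/(q-1)}$ for $0\le z\le q-1$. Let $g$
belong to the reduced Gr\"obner basis. Its leading monomial is a
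variable times a standard monomial, so $\deg g\le d$.

Since $g$ vanishes on all solutions, the system $\cF\cup\{1-g^{q-1}\}$
is unsatisfiable. By Theorem~\ref{th:main} it has a refutation of degree
at most $D(n,q,k)+(q-1)d$. Multiply every line by~$g$. The inferences
remain valid, the last line becomes~$g$, and all degrees are at most
$D(n,q,k)+qd$. The added axiom turns into $g-g^q$, which vanishes on
$\F_q^n$, and the other axioms turn into multiples of themselves. By
Fact~\ref{fact:grid} and~\eqref{eq:closure}, all of these can be derived
from $\cF$ within the same degree bound.
\end{proof}

For CNF formulas of fixed width we can get strictly below $n/2$. This
gives the upper bound in Theorem~\ref{th:cnf}.

\begin{proposition}
\label{pr:strict}
For every $k$ there is a constant $c_k>0$ such that, over any field,
every unsatisfiable $k$-CNF formula over $n$ variables has a refutation
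of degree at most $(1/2-c_k)n+O_k\bigl(\sqrt{n\ln(2n)}\bigr)$.
\end{proposition}

\begin{proof}
We first show that if $q=2$ and $|\Delta|\le2^s$ with $s\le n$, then
Lemma~\ref{lem:tail} holds with $s/2+y$ in place of $n/2+y$. Let
$\theta=4y/n$, $\lambda=\exp(\theta)$, and $\kappa=\log_2(1+\lambda)\ge1$.
Every down-set satisfies
$\sum_{e\in\Delta}\lambda^{|e|}\le|\Delta|^\kappa$, by induction on the
number of coordinates. Indeed, splitting on the last coordinate gives
two down-sets of sizes $a\ge b$, and
$a^\kappa+\lambda b^\kappa\le(a+b)^\kappa$ because
$(a+b)^\kappa-a^\kappa$ is nondecreasing in~$a$ and equals
$\lambda b^\kappa$ at $a=b$. So the average of $\lambda^{|e|}$
over~$\Delta$ is at most
\[
2^{s(\kappa-1)}=\Bigl(\frac{1+\lambda}{2}\Bigr)^{s}
\le\exp\bigl(\theta s/2+\theta^2n/8\bigr),
\]
and Markov's inequality gives the claim.

Now we use induction on~$k$, starting with $c_1=1/2$. Let $k\ge2$ and
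$\beta=c_{k-1}/(2k)$. We may assume that the formula has no empty
clause. Choose a maximal family of clauses over pairwise disjoint sets
of variables.

Suppose that the family has at least $\beta n$ members. The leading
monomial of a clause is the product of its variables, so the down-set in
Lemma~\ref{lem:construct} has size at most
$2^n(1-2^{-k})^{\beta n}\le2^s$ for $s=(1-\beta2^{-k})n$. The proof of
Theorem~\ref{th:main} then goes through with $s/2$ in place of $n/2$.

Otherwise, the set $X$ of variables in the family has size at most
$c_{k-1}n/2$ and meets every clause. Every assignment $\sigma$ to~$X$
leaves an unsatisfiable $(k-1)$-CNF formula, which we refute by
induction. Multiply that refutation by
$\delta_\sigma=\prod_{x\in X}\delta_{\sigma(x)}(x)$. For each clause~$f$,
the polynomial $\delta_\sigma\cdot(f|_\sigma-f)$ vanishes on $\{0,1\}^n$,
so Fact~\ref{fact:grid} lets us derive $\delta_\sigma\cdot f|_\sigma$ from the
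original formula. Thus we can derive $\delta_\sigma$ at an extra cost of
at most $|X|+k$ in degree, and $\sum_\sigma\delta_\sigma=1$. Both cases
are covered by $c_k=\min\{\beta2^{-k-1},c_{k-1}/2\}$.
\end{proof}

\section{A Matching Degree Lower Bound for Random Formulas}
\label{sec:lower}

In this section we prove the lower bound in Theorem~\ref{th:cnf}, using
the operator method of Razborov~\cite{Raz98} and Alekhnovich and
Razborov~\cite{AR03}; compare also~\cite{Con26}.

\begin{theorem}
\label{th:lower}
Fix $k\ge100$. Let $F$ consist of $2^kn$ clauses with exactly $k$
literals over $n$ variables, chosen independently and uniformly. With
probability $1-o(1)$ as $n\to\infty$, the formula $F$ is unsatisfiable
and, over every field, has no refutation of degree at most
$(1/2-4/\sqrt k)n$.
\end{theorem}

Put $\eta=1/\sqrt k$, $w=(1/2-\eta)n$, $\ell=\lceil\eta n\rceil$, and
$d=\lfloor w-2\ell\rfloor$. We take $n$ so large that $\ell\le n/8$ and
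$d\ge\max\{k,(1/2-4\eta)n\}$. For a set $W$ of variables, let $F_W$
consist of the clauses that have all their variables in~$W$. Clauses are
counted with multiplicity.

\begin{lemma}
\label{lem:random}
With probability $1-o(1)$, the formula $F$ is unsatisfiable and
\begin{enumerate}
\item[(a)] $|F_W|\le\ell$ whenever $|W|\le w$;
\item[(b)] $|F_W|<|W|$ whenever $1\le|W|\le\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The expected number of satisfying assignments is
$2^n(1-2^{-k})^{2^kn}\le(2/\mathrm e)^n$. A random clause lies in $F_W$
with probability at most $(|W|/n)^k$. So a fixed set $W$ violates (a)
with probability at most
\[
\binom{2^kn}{\ell}\Bigl(\frac12-\eta\Bigr)^{k\ell}
\le\bigl(\mathrm e\sqrt k\,\mathrm e^{-2\sqrt k}\bigr)^{\ell}
\le\mathrm e^{-\ell\sqrt k}\le\mathrm e^{-n},
\]
and there are at most $2^n$ such sets. Finally, (b) fails with
probability at most
\[
\sum_{s=1}^{\ell}\binom ns\binom{2^kn}{s}\Bigl(\frac sn\Bigr)^{ks}
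\le\sum_{s=1}^{\ell}\Bigl(4\mathrm e^2\Bigl(\frac{2s}{n}\Bigr)^{k-2}\Bigr)^{s}
\le\sum_{s=1}^{\ell}\Bigl(\frac sn\Bigr)^{s}=O(1/n).
\qedhere
\]
\end{proof}

Fix a formula $F$ with these properties. Call a set $W$ of variables
\emph{closed} if, for any at most $\ell$ clauses outside $F_W$, we can
pick from each clause a variable outside~$W$ so that the picked
variables are distinct. The set of all variables is closed, and so is
the empty set, by (b) and Hall's theorem.

The intersection of two closed sets $W_1,W_2$ is closed. To see this,
match the given clauses that are not in $F_{W_1}$ to variables
outside~$W_1$. Match the remaining ones to variables outside~$W_2$;
these variables lie in~$W_1$, so the two matchings do not clash. Hence
every set $S$ has a smallest closed superset $\cl(S)$.

\begin{lemma}
\label{lem:closure}
If $|S|\le d$, then $|\cl(S)|\le w$.
\end{lemma}

\begin{proof}
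Start with $W=S$. We enlarge $W$ while maintaining $|W|\le w$ and
$|W|\le|S|+|F_W|$, which by (a) imply $|W|\le|S|+\ell$. If $W$ is not
closed, Hall's theorem gives $j\le\ell$ clauses outside $F_W$ that
together have fewer than $j$ variables outside~$W$. Add these variables
to~$W$. Then $|F_W|$ grows by at least~$j$, and the new set has size at
most $|S|+2\ell\le w$, so both conditions are preserved. The process
ends with a closed superset of~$S$.
\end{proof}

Let $J_W\subseteq P$ be the ideal generated by $F_W$ and all domain
axioms, and let $R_W(p)$ be the normal form of $p$ modulo~$J_W$. We
write $\Vars(p)$ for the set of variables in~$p$.

\begin{lemma}
\label{lem:locality}
Let $W$ be closed, and let $W\subseteq W'$ with $|W'|\le w$. If
$\Vars(p)\subseteq W$, then $R_{W'}(p)=R_W(p)$, and this polynomial has
all its variables in~$W$.
\end{lemma}

\begin{proof}
There are at most $\ell$ clauses in $F_{W'}\setminus F_W$. As $W$ is
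closed, some assignment $\sigma$ to all variables outside~$W$ satisfies
them. Substituting $\sigma$ maps $J_{W'}$ into $J_W$. So for
$g=R_{W'}(p)$ we have $p-g|_\sigma\in J_W\subseteq J_{W'}$. The monomials
of $g|_\sigma$ divide monomials of~$g$. They are therefore standard for
$J_{W'}$, and hence also for~$J_W$. Thus $g|_\sigma$ is the normal form
of $p$ modulo both ideals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Define a linear map $R\colon P_d\to P_d$ by setting
$R(m)=R_{\cl(\Vars(m))}(m)$ for monomials~$m$. By
Lemma~\ref{lem:locality}, we have $R(p)=R_W(p)$ whenever $p\in P_d$ and
$W$ is a closed set of size at most~$w$ that contains $\Vars(p)$.

Taking $W=\emptyset$ gives $R(1)=1$. If $f$ is a clause or a domain
axiom, then we may take $W=\cl(\Vars(f))$ by Lemma~\ref{lem:closure},
and get $R(f)=0$. Next, let $m$ be a monomial of degree less than~$d$,
and let $W=\cl(\Vars(x_im))$. Then $R(m)=R_W(m)$ has degree less
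than~$d$ and has all its variables in~$W$. Hence
\[
R(x_im)=R_W(x_im)=R_W\bigl(x_iR(m)\bigr)=R\bigl(x_iR(m)\bigr).
\]
By linearity, $R(p)=0$ implies $R(x_ip)=0$ for all $p$ of degree less
than~$d$. So $R$ vanishes on every line of a derivation of degree at
most~$d$, and no such derivation can reach~$1$.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclusion}

We have shown that polynomial calculus refutes every unsatisfiable
Boolean system of degree $o(n)$ in degree $(1/2+o(1))n$, and that no
constant below $1/2$ works for all constant-width CNF formulas. Both
statements hold over every field.

It would be good to understand the lower-order terms. We do not know
whether the term $\sqrt{n\log n}$ in Theorem~\ref{th:main} is needed, or
whether the term $k$ can be replaced by $k/2$ when $k$ is linear in~$n$.
For $k$-CNF formulas, there is a wide gap between the constant $c_k$
from Proposition~\ref{pr:strict} and the value $4/\sqrt k$ from
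Theorem~\ref{th:lower}.

Another question concerns static proof systems. Our argument relies on
multiplying polynomials after their degree has fallen, and it fails for
Nullstellensatz refutations of general linear equations. This leaves
open whether CNF formulas of constant width can require degree
$(1-\eps)n$ in Nullstellensatz, Sherali--Adams, or sums-of-squares.

\begin{thebibliography}{FSTW21}
\small

\bibitem[Alo99]{Alo99}
N.~Alon. Combinatorial Nullstellensatz.
\emph{Combinatorics, Probability and Computing}, 8, 1999.

\bibitem[AR03]{AR03}
M.~Alekhnovich and A.~A. Razborov. Lower bounds for polynomial calculus:
Non-binomial case. \emph{Proceedings of the Steklov Institute of
Mathematics}, 242:18--35, 2003.

\bibitem[BBG24]{BBG24}
T.~Bauer, G.~Blachar, and B.~Greenfeld. Rank-stability of polynomial
equations. arXiv:2401.04676, 2024.

\bibitem[BGIP01]{BGIP01}
S.~Buss, D.~Grigoriev, R.~Impagliazzo, and T.~Pitassi. Linear gaps
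between degrees for the polynomial calculus modulo distinct primes.
\emph{Journal of Computer and System Sciences}, 62, 2001.

\bibitem[BI10]{BI10}
E.~Ben-Sasson and R.~Impagliazzo. Random CNF's are hard for the
polynomial calculus. \emph{Computational Complexity}, 19, 2010.

\bibitem[BI13]{BI13}
C.~Beck and R.~Impagliazzo. Strong ETH holds for regular resolution. In
\emph{Proceedings of STOC}, 2013.

\bibitem[BT16]{BT16}
I.~Bonacina and N.~Talebanfard. Improving resolution width lower bounds
for $k$-CNFs with applications to the Strong Exponential Time
Hypothesis. \emph{Information Processing Letters}, 116:120--124, 2016.

\bibitem[CEI96]{CEI96}
M.~Clegg, J.~Edmonds, and R.~Impagliazzo. Using the Groebner basis
algorithm to find proofs of unsatisfiability. In \emph{Proceedings of
STOC}, 1996.

\bibitem[CG23]{CG23}
A.~Caminata and E.~Gorla. Solving degree, last fall degree, and related
invariants. \emph{Journal of Symbolic Computation}, 114, 2023.
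arXiv:2112.05579.

\bibitem[Con26]{Con26}
J.~Conneryd. Random $(\log n)$-CNF formulas are hard for depth-2 Frege
with modular gates. arXiv:2610.40397, 2026.

\bibitem[DS26]{DS26}
I.~Di~Muzio and I.~Semaev. On the solving degree and complexity of
Gr\"obner basis computation over finite fields. arXiv:2611.32456, 2026.

\bibitem[EG21]{EG21}
G.~Elek and {\L}.~Grabowski. Almost commuting matrices with respect to
the rank metric. \emph{Groups, Geometry, and Dynamics}, 15, 2021.
arXiv:1708.05338.

\bibitem[FKG71]{FKG71}
C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre. Correlation inequalities
on some partially ordered sets. \emph{Communications in Mathematical
Physics}, 22, 1971.

\bibitem[FSP16]{FSP16}
H.~Fawzi, J.~Saunderson, and P.~A. Parrilo. Sparse sums of squares on
finite abelian groups and improved semidefinite lifts.
\emph{Mathematical Programming}, 160, 2016.

\bibitem[FSTW21]{FSTW21}
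M.~A. Forbes, A.~Shpilka, I.~Tzameret, and A.~Wigderson. Proof
complexity lower bounds from algebraic circuit complexity. \emph{Theory
of Computing}, 17, 2021.

\bibitem[GRT26]{GRT26}
V.~Guruswami, X.~Ren, and S.~Tang. Strong inapproximability for a
promise rank problem. arXiv:2605.11545, 2026.

\bibitem[Har60]{Har60}
T.~E. Harris. A lower bound for the critical probability in a certain
percolation process. \emph{Proceedings of the Cambridge Philosophical
Society}, 56, 1960.

\bibitem[IPS99]{IPS99}
R.~Impagliazzo, P.~Pudl\'ak, and J.~Sgall. Lower bounds for the
polynomial calculus and the Gr\"obner basis algorithm.
\emph{Computational Complexity}, 8, 1999.

\bibitem[Mou99]{Mou99}
B.~Mourrain. A new criterion for normal form algorithms. In
\emph{Proceedings of AAECC-13}, 1999.

\bibitem[NW15]{NW15}
Z.~Nie and A.~Y. Wang. Hilbert functions and the finite degree Zariski
closure in finite field combinatorial geometry. \emph{Journal of
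Combinatorial Theory, Series A}, 134, 2015.

\bibitem[Pan26]{Pan26}
S.~Pang. A degree--size relation for resolution over polynomials.
arXiv:2610.00837, 2026.

\bibitem[Pot17]{Pot17}
A.~Potechin. A note on amortized branching program complexity. In
\emph{Proceedings of CCC}, 2017. arXiv:1611.06632.

\bibitem[Raz92]{Raz92}
A.~A. Razborov. On submodular complexity measures. In \emph{Boolean
Function Complexity}. Cambridge University Press, 1992.

\bibitem[Raz98]{Raz98}
A.~A. Razborov. Lower bounds for the polynomial calculus.
\emph{Computational Complexity}, 7, 1998.

\bibitem[Sal23]{Sal23}
F.~Salizzoni. An upper bound for the solving degree in terms of the
degree of regularity. Preprint, 2023.

\bibitem[ST21]{ST21}
I.~Semaev and A.~Tenti. Probabilistic analysis on Macaulay matrices over
finite fields and complexity of constructing Gr\"obner bases.
\emph{Journal of Algebra}, 565, 2021.

\end{thebibliography}

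\end{document}
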